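# Arbitrarily Fast Growth for Minimal Surfaces and the Allen–Cahn Equation

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $\Phi$ be any function. For a generic metric on a closed, orientable $3$-manifold, there are infinitely many $k$ for which the Allen–Cahn Equation with small parameter has at least $\Phi(k)$ solutions of Morse Index $k$. The same holds for embedded minimal surfaces of bounded area, counted by index or by genus. The reason is that metrics carrying a continuum of closed, embedded minimal surfaces are $C^\infty$-dense.

## 1 - Introduction.

**1.1 - Main Results.** Let $M$ be a closed, connected, orientable $3$-manifold. Given a Riemannian metric $g$ and $\epsilon>0$, the **Allen–Cahn Equation** is:
$$\epsilon^2\Delta_gu=u^3-u.$$
Its solutions are the critical points of the energy:
$$\mathcal E_{\epsilon,g}(u)=\int_M\frac\epsilon2|\nabla u|^2+\frac1{4\epsilon}(1-u^2)^2\,\mathrm{dVol},$$
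and non-degeneracy and Morse Index refer to the Hessian of this functional. Let $\mathcal M$ be the space of smooth metrics on $M$ with the $C^\infty$ topology. A property is **generic** if it holds on a countable intersection of dense open subsets of $\mathcal M$.

Using Morse Homology, Smith [21] showed that, for generic $g$ and for $\epsilon^{-2}$ outside the spectrum of $-\Delta_g$, every index below that of the zero solution is attained by a pair of solutions $\pm u$.

As $\epsilon$ tends to $0$, solutions of bounded energy and index concentrate along minimal surfaces. In this paper, a **minimal surface** of $g$ is smooth, closed, embedded and two-sided, but need not be connected. It **bounds** if it is the boundary of a domain. Its index and non-degeneracy refer to $-J$, where $J=\Delta+|A|^2+\mathrm{Ric}(\nu,\nu)$ is the Jacobi operator. A metric is **bumpy** if no closed, immersed minimal surface has a non-trivial Jacobi field.

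The geometric counterpart of Smith's theorem says that a bumpy metric has a minimal surface of every positive index. It is due to Chodosh and Mantoulidis [2], building on [6] (c.f. also [17] and [26]). Chu and Stern [3] have since found, for generic $g$, infinitely many minimal surfaces of bounded area. For the round sphere, lower bounds on the number of minimal surfaces of given genus appear in [14] and [15].

A bumpy metric has only finitely many minimal surfaces of index $k$ and area at most $A$ (c.f. [20]). The topology of the underlying space forces one of them for each $k$, once $A$ is large enough. It is natural to ask how fast the true number grows with $k$. We show that no rate bounds it.

**Theorem 1.1.1**

*Let $\Phi:\mathbb N\to\mathbb N$ be any function. For generic $g\in\mathcal M$, there exist $E>0$ and infinitely many $k$ with the following property. For all sufficiently small $\epsilon$, the Allen–Cahn Equation has at least $\Phi(k)$ non-degenerate solutions of Morse Index $k$ and energy less than $E$.*

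This follows from a statement about surfaces:

**Theorem 1.1.2**

*Let $\Phi:\mathbb N\to\mathbb N$ be any function. For generic $g\in\mathcal M$, there exists $A>0$ such that:*

*(1) for infinitely many $k$, there are at least $\Phi(k)$ non-degenerate, bounding minimal surfaces of index $k$ and area less than $A$; and*

*(2) for infinitely many $\gamma$, there are at least $\Phi(\gamma)$ non-degenerate, connected minimal surfaces of genus $\gamma$ and area less than $A$.*

Both rest on the following perturbation result:

**Theorem 1.1.3**

*The metrics having a smooth one-parameter family of pairwise distinct, connected minimal surfaces are dense in $\mathcal M$. In particular, the set of bumpy metrics has empty interior.*

**Remark:** The analogue of Theorem 1.1.3 for closed geodesics on surfaces is false, since negatively curved metrics form an open set of bumpy metrics. We do not know whether these theorems hold above dimension $3$. $\square$

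**Remark:** The generic set necessarily depends on $\Phi$. In Theorem 1.1.1, how small $\epsilon$ must be depends on $k$, and we claim no rate of growth in terms of $\epsilon$. $\square$

The passage from a dense set of degenerate systems to arbitrarily fast generic growth is borrowed from dynamics, where it is due to Kaloshin [11] (c.f. also [1] and [8]). Our work lies in proving Theorem 1.1.3.

We start from two minimal surfaces which cross, and replace each curve of intersection by a Scherk tower with $m$ handles. This is the desingularisation of Kapouleas [12] and Traizet [22]. A general version of it is announced in [13], but we do not use that result. The point for us is that the handles can slide along the curve. A conservation law, of the kind found in Whitham's modulation theory [25], shows that sliding meets no resistance at any order in $1/m$.

To remove the remaining error, we avoid inverting the Jacobi operator, which has many small eigenvalues. The sliding surfaces foliate part of each handle, and there any small mean curvature can be cancelled by a conformal change of metric. We therefore only have to solve the minimal surface equation away from this region, and the rest of the tower is stable.

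## 2 - Sliding Towers.

**2.1 - Preliminaries and Crossing Pairs.** We take the mean curvature to be $H=\mathrm{div}\,\nu$. A normal variation $u\nu$ of any surface then changes $H$ to first order by $-Ju$, and:
$$H_{e^{2\varphi}g}=e^{-\varphi}(H_g+2\partial_\nu\varphi).\tag{A}$$
By the Implicit Function Theorem, a non-degenerate minimal surface persists, with the same index, under small changes of the metric. We use the following known results.

**(R1)** Bumpy metrics are generic [23].

**(R2)** For a dense set of metrics, any two minimal surfaces with no common component are transverse [24].

**(R3)** Every bumpy metric has a minimal surface of index $1$ which is a multiplicity one limit of Allen–Cahn solutions, and which therefore bounds [2]. For generic metrics, the union of all bounding minimal surfaces is dense in $M$ [7].

**(R4)** Let $\Sigma$ be a non-degenerate, bounding minimal surface of index $k$. For all small $\epsilon$, there is a solution $u_\epsilon$ of the Allen–Cahn Equation such that, as $\epsilon\to0$, $u_\epsilon$ tends to $+1$ and $-1$ on the two sides of $\Sigma$ and its energy tends to $\frac{2\sqrt2}3\mathrm{Area}(\Sigma)$ [19]. For small $\epsilon$, its index is at least $k$ [5], [9], and its index plus nullity is at most $k$ [2]. It is thus non-degenerate of index $k$.

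The next perturbation is a variant of one used in [10].

**Proposition 2.1.1**

*Let $\Sigma_1,\dots,\Sigma_n$ be minimal surfaces of $g$. There exists $\zeta\in C^\infty(M)$ such that, for all small $\tau>0$, each $\Sigma_i$ is a non-degenerate minimal surface of $e^{2\tau\zeta}g$ with unchanged area and index. If these surfaces are cut along given closed, embedded curves, then, for all small $\tau>0$, the Dirichlet problem for $J$ on the cut surfaces also has trivial kernel.*

**Proof:** Let $C$ range over the distinct connected components of these surfaces. Let $\zeta_C$ be a smooth function equal to $d(\cdot,C)^2$ near $C$ and positive off $C$, and let $\zeta=\prod_C\zeta_C$. Both $\zeta$ and $d\zeta$ vanish along $C$, so $C$ remains minimal with the same induced metric. By (A), the operator $-J$ increases by:
$$2\tau\,\mathrm{Hess}(\zeta)(\nu,\nu)=4\tau\prod_{C'\neq C}\zeta_{C'}.$$
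By unique continuation, this function is positive on a dense open subset of $C$. Every eigenvalue of the closed or Dirichlet problem is thus continuous and strictly increasing in $\tau$. For small $\tau>0$, the negative eigenvalues stay negative and all the others are positive. $\square$

A **crossing pair** consists of two minimal surfaces $S_1$ and $S_2$ which meet transversally along a non-empty curve $\Gamma$, and which satisfy $[S_1]+[S_2]=0$ in $H_2(M;\mathbb Z_2)$.

**Proposition 2.1.2**

*The metrics having a crossing pair of non-degenerate surfaces form a dense open subset of $\mathcal M$.*

**Proof:** Openness follows from persistence. For density, let $g$ be a bumpy metric for which the bounding minimal surfaces are dense. By (R3), some bounding minimal surface $S$ has an unstable component $C$. Let $\phi>0$ be the first eigenfunction of $C$. For $0<|\tau|<\tau_0$, the normal graphs of $\tau\phi$ foliate a punctured neighbourhood of $C$, and their mean curvature vectors point away from $C$.

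Some bounding minimal surface $S'$ has a component $C'\ne C$ which enters this punctured neighbourhood. Suppose that $C'$ is disjoint from $C$. At a minimum of $|\tau|$ over $C'$, it then touches a leaf from the side towards which the mean curvature vector of that leaf points. This contradicts the maximum principle, so $C'$ meets $C$.

Remove from $S$ and $S'$ their common components, and call the results $S_1$ and $S_2$. Since $S$ and $S'$ are embedded, $C\subseteq S_1$ and $C'\subseteq S_2$. Moreover $[S_1]+[S_2]=[S]+[S']=0$. By the strong maximum principle and unique continuation, $C'$ passes from one side of $C$ to the other near any common point. The two surfaces therefore persist and continue to meet for all nearby metrics. By (R2), they are transverse for metrics arbitrarily close to $g$. $\square$

Until the end of Section 2.6, we fix $g$ and a crossing pair $(S_1,S_2)$. By Proposition 2.1.1, after an arbitrarily small conformal change, we may assume that:
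$$\text{on }S_1\text{ and }S_2\text{ cut along }\Gamma,\text{ the Dirichlet problem for }J\text{ has trivial kernel.}\tag{B}$$

**2.2 - Scherk's Surfaces.** Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. For $|c|<1$, we give $\mathbb R^2\times\mathbb T$ the flat metric:
$$h_c=dY_1^2-2c\,dY_1dY_2+dY_2^2+dz^2,$$
and we define:
$$T_c=\{\sinh Y_1\sinh Y_2-c\cosh Y_1\cosh Y_2=\cos z\}.$$
Let $\cos2\alpha=-c$. In the orthonormal coordinates $X_1=(Y_1+Y_2)\cos\alpha$ and $X_2=(Y_1-Y_2)\sin\alpha$, this equation reads:
$$\cos^2\alpha\,\cosh(X_1/\cos\alpha)-\sin^2\alpha\,\cosh(X_2/\sin\alpha)=\cos z.$$
Thus $T_c$ is one period of Scherk's singly periodic minimal surface.

We recall its classical properties (c.f. [12] and [18]). Its Gauss map $\nu$ is a conformal diffeomorphism onto $S^2$ minus four points, and these points span the equatorial plane. In particular, $|A|>0$, and the Jacobi operator is:
$$J_c=\tfrac12|A|^2(\Delta_{S^2}+2).$$
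Bounded Jacobi fields extend across the punctures and are therefore linear functions of $\nu$. Those which tend to zero at infinity are the multiples of $\nu_3=\langle\nu,\partial_z\rangle$.

Outside a compact **core**, $T_c$ consists of four **wings**. On each wing, one of $\pm Y_1,\pm Y_2$, which we call $\rho$, ranges over $[\rho_0,\infty[$. We give the other coordinate the sign for which it increases along $\nu$. It is then a function $w_0(\rho,z)$ over the wing, and:
$$w_0=\mathrm{const}+O(e^{-\rho}),\qquad \nu_3,\,|A|=O(e^{-\rho}),\qquad J_c=\partial_\rho^2+\partial_z^2+O(e^{-\rho}).$$
These estimates hold with all derivatives, locally uniformly in $c$. We define:
$$I(c)=\int_{T_c}\nu_3^2\,\mathrm{dArea}>0.$$

Let $\Gamma_0$ be a component of $\Gamma$, and let $d_i$ be the signed distance to $S_i$. Along $\Gamma_0$, we set:
$$c=\langle\nabla d_1,\nabla d_2\rangle,\qquad\lambda=I(c)^{-1/2}.$$
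We parametrise $\Gamma_0$ by $t\in\mathbb R/\Lambda\mathbb Z$ so that $\lambda\,dt$ is arclength, and we extend $t$ to be constant on normal discs. Let $y_i=d_i/(\lambda\sqrt{1-c^2})$. For small $r_0$, $(y_1,y_2,t)$ are coordinates on the tube $|y_1|,|y_2|<2r_0$. In this tube $S_i=\{y_i=0\}$, and along $\Gamma_0$:
$$g=\lambda^2(dy_1^2-2c\,dy_1dy_2+dy_2^2+dt^2).$$

Let $\mathcal T\subseteq\mathbb R^2\times\mathbb T\times\Gamma_0$ be the hypersurface whose fibre over $t$ is $\mathcal T_t=T_{c(t)}$. We choose $\rho_0$ independent of $t$ and so large that $|\nu_3|<1/20$ on the wings.

For $j\geqslant-1$, let $\mathcal P_j$ be the space of smooth functions on $\mathcal T$ which, on each wing, are the sum of two terms. The first is a polynomial in $\rho$ of degree at most $j$ whose coefficients are smooth functions of $t$ alone. It is zero when $j=-1$. The second is $O(e^{-\delta\rho})$, together with all its derivatives, for some $\delta>0$.

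**Proposition 2.2.1**

*Let $j\geqslant1$, and let $f\in\mathcal P_{j-2}$ satisfy $\int_{\mathcal T_t}f\nu_3=0$ for all $t$. There exists $u\in\mathcal P_j$ such that $J_{c(t)}u=f$ on every fibre.*

**Proof:** On each wing, we integrate the polynomial part of $f$ twice and cut off the result. This gives $u_0\in\mathcal P_j$ with $f-J_cu_0\in\mathcal P_{-1}$. By Green's formula, $J_cu_0$ is orthogonal to $\nu_3$. We may thus assume that $f\in\mathcal P_{-1}$.

Choose $\delta\in]0,1[$ smaller than the decay rate of $f$. Let $\mathcal D$ be the $8$-dimensional space spanned by cut-offs of $1$ and $\rho$ on the four wings. The indicial roots of $J_c$ are the integers. By [16], the operator:
$$J_c:e^{-\delta\rho}H^2\oplus\mathcal D\to e^{-\delta\rho}L^2$$
is therefore Fredholm. The annihilator of its image consists of the Jacobi fields $\xi\in e^{\delta\rho}L^2$ which are orthogonal to $J_c\mathcal D$. On each wing, such a field equals $a+b\rho$ up to an exponentially small term, and Green's formula against $\mathcal D$ gives $a=b=0$. Hence $\xi$ is a multiple of $\nu_3$, and the equation can be solved on each fibre.

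It remains to choose the solution smoothly in $t$. We identify nearby fibres by diffeomorphisms which preserve $(\rho,z)$ on the wings. Let $f_0$ be compactly supported with $\int f_0\nu_3\ne0$. The maps $(u,\mu)\mapsto J_{c(t)}u+\mu f_0$ form a smooth family of surjective Fredholm operators, and so locally have a smooth family of right inverses. Applied to $f$, these give $\mu=0$. We patch the local solutions using a partition of unity in $t$. Interior elliptic estimates then give the decay of all derivatives. $\square$

**2.3 - The Formal Solution.** We now describe all positions of the handles at once, by treating $z$ and $t$ as independent variables. Given $\ell\geqslant0$ and a positive function $\kappa(t)$, consider the commuting vector fields:
$$E_1=\partial_{Y_1},\qquad E_2=\partial_{Y_2},\qquad E_3=\kappa\,\partial_z+\ell\,\partial_t.$$
They span a foliation of $\mathbb R^2\times\mathbb T\times\Gamma_0$. We give its leaves the metric $\langle E_a,E_b\rangle=g_{ab}(\ell Y,t)$, wherever this is defined. For $\ell>0$, the map $\pi(Y,z,t)=(\ell Y,t)$ is a local isometry from each leaf into $(M,\ell^{-2}g)$. For $\ell=0$ and $\kappa=1$, the leaves are the level sets of $t$, with metric $\lambda^2h_c$.

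Fix a smooth vector field $Z$ along $\mathcal T$, with no $\partial_t$ component, such that $h_c(Z,\nu)>0$. On each wing, we take $Z$ to be the coordinate vector field in the direction in which the wing is a graph. For a function $v$ on $\mathcal T$, let $\mathcal T_v$ be the image of $p\mapsto p+v(p)Z(p)$.

The hypersurface $\mathcal T_v$ cuts each leaf in a surface. Let $n=\sum n^aE_a$ be the unit normal of these surfaces within the leaves, and let $\mathcal H$ be their mean curvature. We regard both as functions on $\mathcal T$. At each point, they depend smoothly on $\ell$ and on the jets of $v$ and $\kappa$, near $(\ell,v,\kappa)=(0,0,1)$. When $\ell=0$, they only involve derivatives along the fibres.

We call the pair $(v,\kappa)$ **admissible** if it is given by finite sums:
$$v=\sum_{j\geqslant1}\ell^jv_j,\qquad\kappa=1+\sum_{j\geqslant1}\ell^j\kappa_j,\qquad v_j\in\mathcal P_j,\quad\kappa_j\in C^\infty(\Gamma_0).$$
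We then write $\sum\ell^j\mathcal H_j$ for the Taylor series of $\mathcal H$ at $\ell=0$, so that $\mathcal H_0=0$.

Consider a wing. Let $r=\ell\rho$, and let $x$ be the remaining coordinate $\pm y_i$, signed as in Section 2.2. The mean curvature of a graph $x=f(r,t)$ in $(M,g)$ has the form:
$$H(f)=a^{ij}(r,t,f,df)\,\partial_i\partial_jf+a^0(r,t,f,df).$$
Since $S_1$ and $S_2$ are minimal, $H(0)=0$. The wing of $\mathcal T_v$ is the graph of $w=w_0+v$. By the bound on the degree of $v_j$:
$$w=P(\ell\rho,t,\ell)+\tilde w,$$
where $P(r,t,\ell)$ is polynomial in $(r,\ell)$, and $\tilde w$ decays exponentially in $\rho$.

**Proposition 2.3.1**

*Let $(v,\kappa)$ be admissible. On each wing, for $\ell$ small and $\ell\rho\leqslant r_0$:*
$$\mathcal H=\ell^2G(\ell\rho,t,\ell)+\tilde{\mathcal H},\tag{C}$$
*where $G=\ell^{-1}H(\ell P)$ is smooth up to $r=\ell=0$, and all derivatives of $\tilde{\mathcal H}$ in $(\rho,z,t,\ell)$ are $O(e^{-\delta\rho})$ for some $\delta>0$. In particular, $\mathcal H_j\in\mathcal P_{j-2}$ for all $j\geqslant1$.*

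**Proof:** Let $D=(\partial_\rho,\kappa\partial_z+\ell\partial_t)$. Then $\mathcal H=a^{ij}D_iD_jw+\ell a^0$, with the coefficients evaluated at $(\ell\rho,t,\ell w,Dw)$. If $w$ is replaced by $P$, this expression becomes $\ell H(\ell P)$. Since $H(0)=0$, $G$ is smooth.

The difference $\tilde{\mathcal H}$ is a combination of $\tilde w$ and its derivatives. The coefficients of this combination, and their derivatives, grow at most polynomially in $\rho$, which gives the decay. Finally, the coefficient of $\ell^j$ in $\ell^2G(\ell\rho,t,\ell)$ is the homogeneous Taylor polynomial of $G$ of degree $j-2$ in $(r,\ell)$, evaluated at $(\rho,1)$. $\square$

The orthogonality required by Proposition 2.2.1 comes from a conservation law. Let:
$$\omega=\sqrt{\det g_{ab}(\ell Y,t)}\;dY_1\wedge dY_2,$$
pulled back from $\mathcal T_v$ to $\mathcal T$. We orient the fibres by $\nu$ and define the formal power series:
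$$\mathcal I(t)=\int_{\mathcal T_t}n^3\,\omega=\sum_j\ell^j\mathcal I_j(t).$$
On the wings of a fibre, $\omega$ contains the factor $\partial_zw$, so the integral of each coefficient converges. At $\ell=0$, we have $\omega=\lambda^3\nu_3\,\mathrm{dArea}$ on the fibres, and $n^3=\nu_3/\lambda$. Our choice of $\lambda$ thus gives:
$$\mathcal I_0=\lambda^2I(c)=1.$$

**Proposition 2.3.2**

*For every admissible pair, as formal power series in $\ell$:*
$$\ell\,\frac{d\mathcal I}{dt}=\int_{\mathcal T_t}\mathcal H\,\omega.\tag{D}$$

**Proof:** Let $F(p,s)$ be a one-parameter family of immersed surfaces in a $3$-manifold, with unit normal $n$. On the total space of the family:
$$d\big(F^*\iota_n\mathrm{dVol}\big)=H\,F^*\mathrm{dVol}.$$
Indeed, we may locally reparametrise so that $\partial_sF$ is normal. The form $F^*\iota_n\mathrm{dVol}$ is then the area form of $F(\cdot,s)$, and the identity is the first variation formula.

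Fix $R$ and let $\ell>0$ be small. The part of $\mathcal T_v$ made of the core and the region $\rho\leqslant R$ is locally the total space of such a family, with $F=\pi$. Since $\pi^*\mathrm{dVol}$ is a constant multiple of $\omega\wedge dt$:
$$d\beta=\mathcal H\,\omega\wedge dt,\qquad\text{where }\beta=\iota_n(\omega\wedge dt).$$
On each fibre, $\beta=\ell n^3\omega$. On $\{\rho=R\}$, $\beta$ is a multiple of $\partial_zw\,dz\wedge dt$, so each of its Taylor coefficients in $\ell$ is exponentially small in $R$. We apply Stokes' Theorem between two fibres, compare Taylor coefficients, and let $R$ tend to infinity. $\square$

**Proposition 2.3.3**

*For every $N$, there is an admissible pair such that $\mathcal H_j=0$ and $\mathcal I_j=0$ for all $1\leqslant j\leqslant N$.*

**Proof:** Suppose that these equations hold at all orders below $j$. Then $\mathcal I_{j-1}$ is constant, and the coefficient of $\ell^j$ in (D) gives:
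$$\int_{\mathcal T_t}\mathcal H_j\nu_3\,\mathrm{dArea}=0.$$
Adding $\ell^j(\dot v,\dot\kappa)$ to $(v,\kappa)$ leaves the lower coefficients unchanged. It changes $\mathcal H_j$ and $\mathcal I_j$ by the linearisations of $\mathcal H$ and $\mathcal I$ at $(\ell,v,\kappa)=(0,0,1)$, and these act fibre by fibre.

When $\dot\kappa=0$, the change in $\mathcal H_j$ is $-\lambda^{-1}J_c(h_c(Z,\nu)\dot v)$. Both $h_c(Z,\nu)$ and its reciprocal lie in $\mathcal P_0$. By Propositions 2.2.1 and 2.3.1, some $\dot v\in\mathcal P_j$ therefore makes $\mathcal H_j$ vanish.

We next correct $\mathcal I_j$. For $\ell=0$ and any $\kappa>0$, the surface $\{(Y/\kappa,z)\ |\ (Y,z)\in T_c\}$ is, within its leaf, a homothetic copy of $T_c$. It is thus minimal, and it has $\mathcal I=\kappa^{-2}$. Its derivative at $\kappa=1$ corresponds to:
$$v_*=-h_c(Y,\nu)/h_c(Z,\nu)\in\mathcal P_0.$$
Adding $\ell^j\mu(t)(v_*,1)$ therefore preserves $\mathcal H_j$ and changes $\mathcal I_j$ by $-2\mu$. Taking $\mu=\mathcal I_j/2$ completes the induction. $\square$

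**2.4 - Approximate Solutions.** Fix $q\geqslant3$, let $N=8q+7$, and apply Proposition 2.3.3 along each component of $\Gamma$. Let $m$ be a large integer. From now on, constants may depend on $q$ but not on $m$.

For each component, the Intermediate Value Theorem gives $\ell\sim\Lambda/2\pi m$ such that $\int_0^\Lambda\kappa\,dt=2\pi m\ell$. For $s\in\mathbb R$, the formula:
$$z_s(t)=s+\ell^{-1}\int_0^t\kappa$$
then defines a map from $\Gamma_0$ to $\mathbb T$ of degree $m$, and $(y,t)\mapsto(y/\ell,z_s(t),t)$ parametrises a leaf.

Near $\Gamma_0$, we define $\Sigma_s$ to be the preimage of $\mathcal T_v$ under this map, with its wings cut off. More precisely, let $\chi(r)$ equal $1$ for $r\leqslant r_0/2$ and vanish near and beyond $r_0$. We take each wing of $\Sigma_s$ to be the graph of:
$$f_s(r,t)=\ell\,\chi(r)\,w(r/\ell,z_s(t),t),\qquad\ell\rho_0\leqslant r\leqslant r_0.$$
Outside the tubes, we let $\Sigma_s$ coincide with $S_1\cup S_2$. We transfer functions on $\mathcal T$, such as $\nu_3$, to $\Sigma_s$ using these parametrisations.

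We have $f_s=O(\ell)$, and on bounded ranges of $\rho$ we have $v=O(\ell)$. For large $m$, this gives the following properties.

(i) $\Sigma_s$ is closed and embedded. It differs from $S_1\cup S_2$ by a mod $2$ cycle lying in a disjoint union of solid tori, so it bounds.

(ii) $\Sigma_s$ converges to $S_1\cup S_2$ smoothly away from $\Gamma$, and its area tends to $\mathrm{Area}(S_1)+\mathrm{Area}(S_2)$.

(iii) The part of $\Sigma_s$ in each tube is connected, with four boundary circles and Euler characteristic $-2m$. It therefore has genus $m-1$.

(iv) With respect to $m^2g$, $\Sigma_s$ has a tubular neighbourhood of uniform width. Its second fundamental form and its velocity in $s$ are uniformly bounded, together with all their derivatives. On the cores, its normal velocity is $-m\ell\lambda\nu_3+o(1)$.

We write $O_*(m^{-p})$ for a function which is $O(m^{-p})$ together with each of its derivatives. Here derivatives are taken in $s$ and with respect to $m^2g$.

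**Proposition 2.4.1**

*There exists $\varphi\in C^\infty(M)$, independent of $s$, such that $\|\varphi\|_{C^N(g)}=O(1/m)$, $\varphi=O_*(1/m)$, and the mean curvature of $\Sigma_s$ with respect to $g_1=e^{2\varphi}g$ is $O_*(m^{-N})$.*

**Proof:** On the cores, $H_g=\mathcal H/\ell=O_*(m^{-N})$. On a wing, let $\bar f=\ell\chi P$, which does not depend on $s$. We redefine $G$ by $H(\bar f)=\ell G$. This does not change $G$ for $r\leqslant r_0/2$, and $G$ now vanishes near $r=r_0$.

For $j\leqslant N$, the polynomial and decaying parts of $\mathcal H_j$ vanish separately. Also, $f_s-\bar f$ is exponentially small in $m$ for $r\geqslant r_0/2$. By (C) and Taylor's Theorem, on the whole wing:
$$H(f_s)=\ell G+O_*(m^{-N}),\qquad|\partial_{r,t}^\alpha G|\leqslant C_\alpha(r+\ell)^{N-1-|\alpha|}.$$

Let $\eta$ be a cut-off function equal to $1$ on $[-1/4,1/4]$ and supported in $]-1/2,1/2[$. Let $b(r,t)$ be the value of $|d(x-\bar f)|_g$ on the graph of $\bar f$. We define:
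$$\varphi=-\frac{\ell G}{2b}\,(x-\bar f)\,\eta\Big(\frac xr\Big)\Big(1-\eta\Big(\frac r{R\ell}\Big)\Big)\qquad(r>0),$$
and we sum over all wings. The summands have disjoint supports. We fix $R$ so large that each support meets $\Sigma_s$ only in its own wing, and so that $|f_s|,|\bar f|<r/4$ for $r\geqslant R\ell/4$.

On the support of $\varphi$, we have $|\partial^\alpha\varphi|\leqslant C_\alpha\ell r^{N-|\alpha|}$ and $r\geqslant R\ell/4$. This gives both bounds on $\varphi$.

By (A), it remains to estimate $\ell G+2\partial_\nu\varphi$ along the wing. For $r\leqslant R\ell$, both terms are $O_*(m^{-N})$. For $r\geqslant R\ell/2$, their sum vanishes on the graph of $\bar f$. Passing to the graph of $f_s$ changes it by $O(\ell r^{N-1}e^{-\delta r/\ell})=O(\ell^N)$, and the same bound holds for its rescaled derivatives. $\square$

Property (iv) continues to hold with respect to $m^2g_1$.

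**2.5 - The Linear Estimate.** Let $J$ be the Jacobi operator of $\Sigma_0$ with respect to $g_1$. We define $a=(\ell\lambda)^{-2}|A_{T_c}|^2$ on the cores and wings, and $a=0$ elsewhere. Let $\theta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $[-1/10,1/10]$ and equal to $1$ outside $]-1/8,1/8[$. We define:
$$Q=80\,a\,\theta(\nu_3).$$
By (iv), this potential is supported where the family moves transversally.

**Proposition 2.5.1**

*There exists $C$ such that, for all large $m$ and all $u\in C^2(\Sigma_0)$:*
$$\|u\|_{L^2}\leqslant C\|(Q-J)u\|_{L^2}.$$

**Proof:** Let $\sigma$ equal $1$ on the cores, $e^{-\rho/2}$ on the wings, and $0$ elsewhere. Let $h=\exp(-8\chi\nu_3^2)$, where $\chi=1$ on the cores, and extend $h$ by $1$.

In the coordinates $(Y,t/\ell)$, the metric $\ell^{-2}g_1$ differs locally from $\lambda^2h_c$ by $O(\ell(1+|Y|))$ in $C^1$. The first and second derivatives of the surface differ from those of the Scherk model by $O(\ell)$. Since the curvature of the model and the derivatives of $h$ decay like $e^{-\rho}$ or faster:
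$$|A|^2+\mathrm{Ric}(\nu,\nu)=a+O(m\sigma+1),\qquad\frac{\Delta h}h=\frac a2\cdot\frac{\Delta_{S^2}e^{-8\nu_3^2}}{e^{-8\nu_3^2}}+O(m\sigma+1).$$
The last quotient equals $-16+304\nu_3^2-256\nu_3^4$.

Since $h>0$, we have $\int|\nabla u|^2\geqslant-\int(\Delta h/h)u^2$. Applying this to half of the Dirichlet integral gives:
$$\int u(Q-J)u\geqslant\frac12\int|\nabla u|^2+\int\big(3-76\nu_3^2+80\,\theta(\nu_3)\big)a\,u^2-C\int(m\sigma+1)u^2.$$
The bracket in the middle term is at least $1$. Thus, writing $\mathcal Q(u)=\int|\nabla u|^2+au^2$:
$$\int u(Q-J)u\geqslant\frac12\mathcal Q(u)-C\int(m\sigma+1)u^2.\tag{E}$$

On the cores, and on the strips $\rho_0\leqslant\rho\leqslant\rho_0+1$, we have $a\geqslant m^2/C$. Integrating $\partial_ru$ outwards from such a strip and using the Cauchy–Schwarz inequality, we obtain, on each wing:
$$\int_{\Gamma_0}u(r,t)^2\,dt\leqslant Cr\,\mathcal Q(u),\qquad\ell\rho_0\leqslant r\leqslant r_0.\tag{F}$$
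It follows that $\int m\sigma u^2\leqslant Cm^{-1}\mathcal Q(u)$. For large $m$, (E) then gives:
$$\mathcal Q(u)\leqslant C\int u(Q-J)u+C\int u^2.$$

Suppose that the proposition is false. Along a sequence $m\to\infty$, there are then functions $u_m$ with $\|u_m\|_{L^2}=1$ and $\|(Q-J)u_m\|_{L^2}\to0$. By the last inequality, $\mathcal Q(u_m)$ is bounded. By (F), the integral of $u_m^2$ over the cores and the region $r\leqslant r_1$ is at most $Cr_1^2+o(1)$.

A subsequence therefore converges, weakly in $H^1$ and strongly in $L^2$ on compact subsets of $(S_1\cup S_2)\setminus\Gamma$, to a function $u$ of unit $L^2$ norm. This function lies in $H^1$ of the cut surfaces and solves the Jacobi equation of $g$. By (F), its trace on $\Gamma$ is zero. This contradicts (B). $\square$

**2.6 - The Exact Family.** We now make all the surfaces of a short subfamily minimal for the same metric.

**Proposition 2.6.1**

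*Let $(S_1,S_2)$ be a crossing pair of $g$, let $A>\mathrm{Area}(S_1)+\mathrm{Area}(S_2)$, and let $j\in\mathbb N$. Every neighbourhood of $g$ contains a conformal metric having a smooth family $(\Sigma'_s)_{|s|\leqslant s_0}$ of bounding minimal surfaces of area less than $A$ and index at least $j$. Moreover, these surfaces contain a smooth family of pairwise distinct connected components of genus at least $j$.*

**Proof:** We arrange (B) and use the preceding constructions. We work with the metric $\hat g=m^2g_1$, and we write $\hat Q=m^{-2}Q$ and $\hat J=m^{-2}J$. The area of $\Sigma_0$ is now $O(m^2)$. Proposition 2.5.1 and interior Schauder estimates, which are uniform by (iv), give:
$$\|u\|_{C^{q+2,1/2}}\leqslant Cm^3\|(\hat Q-\hat J)u\|_{C^{q,1/2}}.\tag{G}$$
Since $\hat Q-\hat J$ is elliptic and self-adjoint, it is invertible.

We first move the error into the support of $Q$. Let $\hat H(u)$ be the mean curvature of the normal graph of $u$ over $\Sigma_0$. By (iv), $\hat H$ is a smooth map from a fixed ball of $C^{q+2,1/2}$ into $C^{q,1/2}$, with derivatives bounded independently of $m$. For $s$ in a fixed interval, $\Sigma_s$ is the graph of a function $u_s=O_*(1)$ with $u_0=0$. We consider the equation:
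$$\mathcal F(s,e):=\hat H(u_s+e)+\hat Qe=0.$$
By Proposition 2.4.1, $\mathcal F(s,0)=O_*(m^{-N})$. For $|s|,\|e\|\leqslant m^{-4}$, the derivative $D_e\mathcal F$ lies within $Cm^{-4}$ of $\hat Q-\hat J$. By (G), its inverse has norm $O(m^3)$. The Contraction Mapping Theorem thus yields a solution $e_s$ for $|s|\leqslant m^{-4}$, with $\|e_s\|=O(m^{3-N})$. It is smooth in all variables, by the Implicit Function Theorem and elliptic regularity.

Now differentiate the equation $i$ times in $s$. The term $(\partial_s^i\mathcal F)(s,e_s)$ is $O(m^{3-N})$. Every other term, apart from $D_e\mathcal F\cdot\partial_s^ie_s$, contains a factor $\partial_s^{i'}e_s$ with $1\leqslant i'<i$. By induction:
$$\|\partial_s^ie_s\|_{C^{q+2,1/2}}=O(m^{3i+3-N}),\qquad0\leqslant i\leqslant q+1.\tag{H}$$
Let $\Sigma'_s$ be the graph of $u_s+e_s$. Its mean curvature is $-\hat Qe_s$.

We now cancel this mean curvature. Let $U=\{|\nu_3|>1/20\}\subseteq\Sigma_0$. This set contains a neighbourhood of uniform width of the support of $Q$. By (iv) and (H), $|\partial_s(u_s+e_s)|\geqslant1/C$ over $U$. The map:
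$$(p,s)\mapsto\exp_p\big((u_s+e_s)(p)\,\nu(p)\big)$$
is therefore a diffeomorphism from $U\times]-m^{-4},m^{-4}[$ onto an open set $\Omega\subseteq M$. Its derivatives and those of its inverse are uniformly bounded up to order $q+1$. The surface $\Sigma_s'$ meets $\Omega$ exactly in the image of $U\times\{s\}$.

In these coordinates, the unit normal field of the surfaces $\Sigma'_s$ is $\nu'=b'(\partial_s+V)$, where $V$ is tangent to $U$, and where $b'$, $1/b'$ and $V$ are uniformly bounded in $C^q$. We solve the transport equation:
$$2\,\partial_{\nu'}\psi_0=\hat Qe_s,\qquad\psi_0|_{s=0}=0.$$
Its characteristics move a distance $O(m^{-4})$ in $U$, so $\psi_0$ is supported over a compact subset of $U$. By (H), $\|\psi_0\|_{C^q(\hat g)}=O(m^{3q+6-N})$.

The function $\psi=\eta(m^4s)\psi_0$ extends by zero to a smooth function on $M$. By (A), $\Sigma'_s$ is minimal for $g'=e^{2\psi}g_1$ whenever $|s|<m^{-4}/4$. The cut-off costs a factor $m^{4q}$ in the $C^q$ norm, and undoing the rescaling costs a factor $m^q$. Hence:
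$$\|\psi\|_{C^q(g)}=O(m^{8q+6-N})=O(1/m).$$
Thus $g'$ tends to $g$ in $C^q$ as $m\to\infty$. Since $q$ is arbitrary, $g'$ can be placed in any neighbourhood of $g$.

The assertions about bounding, area and genus follow from (i), (ii) and (iii). The components containing a given tower are pairwise distinct, because $u_s+e_s$ is strictly monotone in $s$ at every point of $U$.

Finally, rescale about the point $t=0$ of $\Gamma_0$. The surface $\Sigma_0'$ and the ambient metric then converge locally in $C^2$ to a singly periodic Scherk surface in $\mathbb R^3$. This surface is not flat, so it is unstable (c.f. [4]). By periodicity, it contains infinitely many disjoint, compact, unstable domains. The index of $\Sigma_0'$ is therefore at least $j$ for large $m$, and the same holds for $\Sigma'_s$ when $|s|\leqslant s_0$ and $s_0$ is small. $\square$

**Proof of Theorem 1.1.3:** Combine Propositions 2.1.2 and 2.6.1. The metrics so obtained are not bumpy, since non-degenerate minimal surfaces are isolated. $\square$

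**2.7 - Counting Solutions.** The genus of the family just constructed, and a bound for its index, are fixed before we decide how many of its members to keep. This is what allows the count to exceed any function.

**Proof of Theorem 1.1.2:** For $A\in\mathbb N$, let $\mathcal A_A$ be the open set of metrics having a crossing pair of non-degenerate surfaces of total area less than $A$. By Proposition 2.1.2, $\bigcup_A\mathcal A_A$ is dense.

For $j\in\mathbb N$, let $\mathcal B_{A,j}$ be the set of metrics which have the surfaces described in (1) for some $k\geqslant j$, and the surfaces described in (2) for some $\gamma\geqslant j$. This set is open, since non-degenerate surfaces persist.

We claim that $\mathcal A_A$ lies in the closure of $\mathcal B_{A,j}$. Given $g\in\mathcal A_A$, Proposition 2.6.1 provides a metric $g'$, as close to $g$ as we wish, together with a family $(\Sigma'_s)$. Let $\gamma\geqslant j$ be the genus of its pairwise distinct components. By compactness of the family, the indices of the $\Sigma'_s$ are bounded by some $K$. Choose $n$ distinct values of $s$, where:
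$$n\geqslant\Phi(\gamma)+\sum_{k=j}^K\Phi(k)+1.$$
By the pigeonhole principle, for some $k\geqslant j$, at least $\Phi(k)$ of the chosen surfaces have index $k$. By Proposition 2.1.1, an arbitrarily small change of $g'$ makes all $n$ surfaces non-degenerate, without changing their areas or indices. The resulting metric lies in $\mathcal B_{A,j}$, which proves the claim.

The set $\mathcal A_A\setminus\mathcal B_{A,j}$ is thus contained in the boundary of an open set, and so is nowhere dense. Removing these countably many sets from $\bigcup_A\mathcal A_A$ leaves a generic set. Every metric in it belongs to some $\mathcal A_A$, and therefore to $\mathcal B_{A,j}$ for all $j$. $\square$

**Proof of Theorem 1.1.1:** Let $g$ and $A$ be as in Theorem 1.1.2, let $k$ be one of the indices given by Part (1), and let $E=\frac{2\sqrt2}3A$. By (R4), for all small $\epsilon$, each of the $\Phi(k)$ surfaces yields a non-degenerate solution of Morse Index $k$ and energy less than $E$. Solutions coming from different surfaces have different limits as $\epsilon\to0$, so they are distinct for all small $\epsilon$. $\square$

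## 3 - Bibliography.

[1] Asaoka M., Abundance of fast growth of the number of periodic points in 2-dimensional area-preserving dynamics, *Comm. Math. Phys.*, **356**, (2017)

[2] Chodosh O., Mantoulidis C., Minimal surfaces and the Allen–Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates, *Ann. of Math.*, **191**, (2020)

[3] Chu A. C.-P., Stern D., Minimal surface doublings and electrostatics for Schrödinger operators, arXiv:2509.18630

[4] Fischer-Colbrie D., Schoen R., The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature, *Comm. Pure Appl. Math.*, **33**, (1980)

[5] Gaspar P., The second inner variation of energy and the Morse index of limit interfaces, *J. Geom. Anal.*, **30**, (2020)

[6] Gaspar P., Guaraco M. A. M., The Allen–Cahn equation on closed manifolds, *Calc. Var. Partial Differential Equations*, **57**, (2018)

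[7] Gaspar P., Guaraco M. A. M., The Weyl law for the phase transition spectrum and density of limit interfaces, *GAFA*, **29**, (2019)

[8] Gonchenko S. V., Shil'nikov L. P., Turaev D. V., On models with non-rough Poincaré homoclinic curves, *Physica D*, **62**, (1993)

[9] Hiesmayr F., Spectrum and index of two-sided Allen–Cahn minimal hypersurfaces, *Comm. Partial Differential Equations*, **43**, (2018)

[10] Irie K., Marques F. C., Neves A., Density of minimal hypersurfaces for generic metrics, *Ann. of Math.*, **187**, (2018)

[11] Kaloshin V., Generic diffeomorphisms with superexponential growth of number of periodic orbits, *Comm. Math. Phys.*, **211**, (2000)

[12] Kapouleas N., Complete embedded minimal surfaces of finite total curvature, *J. Diff. Geom.*, **47**, (1997)

[13] Kapouleas N., Doubling and desingularization constructions for minimal surfaces, arXiv:1012.5788

[14] Kapouleas N., McGrath P., New minimal surface doublings of the Clifford torus and contributions to questions of Yau, arXiv:2411.00613

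[15] Ketover D., Flipping Heegaard splittings and minimal surfaces, arXiv:2211.03745

[16] Lockhart R. B., McOwen R. C., Elliptic differential operators on noncompact manifolds, *Ann. Scuola Norm. Sup. Pisa*, **12**, (1985)

[17] Marques F. C., Montezuma R., Neves A., Morse inequalities for the area functional, arXiv:2003.01301

[18] Montiel S., Ros A., Schrödinger operators associated to a holomorphic map, in *Global Differential Geometry and Global Analysis*, Lecture Notes in Math., **1481**, Springer, (1991)

[19] Pacard F., Ritoré M., From constant mean curvature hypersurfaces to the gradient theory of phase transitions, *J. Diff. Geom.*, **64**, (2003)

[20] Sharp B., Compactness of minimal hypersurfaces with bounded index, *J. Diff. Geom.*, **106**, (2017)

[21] Smith G., Bifurcation of solutions to the Allen–Cahn equation, *J. London Math. Soc.*, **94**, (2016)

[22] Traizet M., Construction de surfaces minimales en recollant des surfaces de Scherk, *Ann. Inst. Fourier*, **46**, (1996)

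[23] White B., On the bumpy metrics theorem for minimal submanifolds, *Amer. J. Math.*, **139**, (2017)

[24] White B., Generic transversality of minimal submanifolds and generic regularity of two-dimensional area-minimizing integral currents, arXiv:1901.05148

[25] Whitham G. B., *Linear and Nonlinear Waves*, Wiley, New York, (1974)

[26] Zhou X., On the multiplicity one conjecture in min-max theory, *Ann. of Math.*, **192**, (2020)
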